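\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\bary}{bar}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Barycenters at a finite radius and Guth's conjecture for large balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
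Guth conjectured that if a metric on a closed hyperbolic $n$-manifold has
less volume than the hyperbolic one, then for every $R$ its universal cover
contains an $R$-ball of more than hyperbolic volume. We prove this, together
with rigidity in the equality case, for all $R$ exceeding a constant that
depends only on $n$. The proof adapts the perturbation argument that Burago
and Ivanov devised for minimal fillings.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection{Entropy vs.\ balls of a given radius: a preliminary discussion}

Let $(M,g_0)$ be a closed hyperbolic manifold and $g$ a metric on $M$ of
smaller volume. By a theorem of Besson, Courtois and Gallot \cite{BCG}, balls
in the universal cover of $g$ grow at a higher exponential rate than
hyperbolic balls. How large must a ball be before the excess shows?

The growth rate does not answer this, for two reasons. First, it can be made
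huge by a system of tubes so thin that they add almost nothing to any ball of
a given radius. Second, if the deficit of volume is tiny, the guaranteed
excess in the rate is tiny too. The coefficient in front of the exponential
could then hide it for an arbitrarily long time.

The second difficulty is the serious one. If the barycenter construction of
\cite{BCG} is cut off at a radius $R$, the estimate of its Jacobian acquires
an error of order $1/R$. To get an exact inequality one must show that this
error is small compared with the deviation of $g$ from $g_0$, however small
that deviation is. Burago and Ivanov \cite{BI} met a difficulty of this kind
when they proved that almost hyperbolic regions are minimal fillings. The
purpose of this paper is to apply their way around it to volumes of balls.

\subsection{Volumes of balls and Guth's conjecture}

For a closed Riemannian $n$-manifold $N$, let $\widetilde V_N(R)$ be the
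largest volume of a ball of radius $R$ in its universal cover. Let $V_0(R)$ be
the volume of a ball of radius $R$ in $\HH^n$.

\begin{conj}[Guth {\cite[Conjecture 2]{Guth}}]\label{conj}
Let $(M,g_0)$ be a closed hyperbolic manifold and $g$ a metric on $M$ with
$\vol(M,g)<\vol(M,g_0)$. Then $\widetilde V_{(M,g)}(R)>V_0(R)$ for all $R>0$.
\end{conj}

The entropy theorems of Katok \cite{Katok} (for $n=2$) and of \cite{BCG} give
the conclusion for $R>R_0(g)$, with no control of $R_0(g)$. Guth asked for an
estimate of this threshold.

At a prescribed radius, most of the known results need a much smaller volume.
Guth \cite{Guth} proved the conclusion for $R=1$ when
$\vol(M,g)<\delta_n\vol(M,g_0)$ with a small constant $\delta_n$. Karam
\cite{Karam}, Balacheff and Karam \cite{BK}, Sabourau \cite{Sab} and Alpert
\cite{Al} reached all $R\ge1$ under further restrictions on the dimension, the
curvature or the volume. Zhang \cite{Zh} recently did so under Guth's
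hypothesis alone. The sharp statement has been proved for surfaces by Chodosh
and Vikman \cite{CV}. In higher dimensions the results just listed either lose
a constant factor in the volume or let the radius depend on the metric. We
remove both defects at once.

\begin{theorem}\label{t:main}
For every $n\ge3$ there is a number $R_0=R_0(n)$ such that
Conjecture~\ref{conj} holds in dimension $n$ for all $R\ge R_0$. Moreover, if
$\vol(M,g)\le\vol(M,g_0)$ and $\widetilde V_{(M,g)}(R)\le V_0(R)$ for a single
$R\ge R_0$, then $g$ is isometric to $g_0$.
\end{theorem}

No assumption is made on the curvature or the injectivity radius of $g$, and
$R_0$ does not depend on $M$. The competitor need not even be homeomorphic
to~$M$:

\begin{theorem}\label{t:degree}
Let $n\ge3$ and $R\ge R_0(n)$. Let $M$ and $N$ be closed connected oriented
Riemannian $n$-manifolds, $M$ hyperbolic, and suppose that there is a map
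$N\to M$ of degree one. If $\widetilde V_N(R)\le V_0(R)$, then
$\vol N\ge\vol M$, with equality only if $N$ is isometric to $M$.
\end{theorem}

\begin{remark}
We do not prove Conjecture~\ref{conj} for $R<R_0(n)$, and we do not compute
$R_0$. As $R\to0$ the conjecture becomes a statement about scalar curvature,
which our method does not see.
\end{remark}

\subsection{Plan of the proof}

In \cite{BI} a manifold is represented by distance-like functions and then
projected to $\HH^n$ by a barycenter construction. The Jacobian of the
projection is a product of two factors. The main factor is at most $1$, with a
quadratic gain away from the equality case. The correction factor has no
first-order term, because the geodesic flow preserves the Liouville measure.
Hence the gain absorbs the correction when the metric is close to hyperbolic.
We follow this scheme with a different small parameter: the metric is
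arbitrary, and $1/R$ is small.

(i) We represent a point $x$ by the function
$(e^{-(n-1)d(x,\cdot)}-e^{-(n-1)R})_+$, adjusted where its integral is small.
We find a map $F$ to $\HH^n$ such that each $F(x)$ is the barycenter of the
values of $F$ with this weight.

(ii) We bound the Jacobian of $F$ by $1$, minus a quadratic gain, plus a
correction due to the cut-off. For the hyperbolic metric the correction is
exactly zero.

(iii) To bound the correction we need upper bounds on distances. We get them
by lifting hyperbolic geodesics through $F$. The first-order term nearly
cancels after integration against the Liouville measure. What remains is
$o(1)$ times the gain as $R\to\infty$.

(iv) All this is done near the points whose unit balls are not too small. We
show separately that the rest of the manifold contributes almost nothing to
the degree.

The barycenter and the determinant inequality in (ii) are those of \cite{BCG}.
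Testing distances on geodesics of the model metric is Katok's idea
\cite{Katok}, and it is also used in \cite{CV}. Step (iv) is a discrete,
relative form of Papasoglu's method of minimal separators \cite{Pap}. This
method was applied to simplicial volume by Alpert \cite{Al0} and combined with
padded partitions by Zhang \cite{Zh}.

\medskip
\noindent{\it Notation.}
Put $h=n-1$. The distance in $\HH^n$ is $\rho$. The letters $c$ and $C$ denote
positive constants depending only on $n$, and $a\lesssim b$ means $a\le Cb$.
Constants $C_T$ may also depend on a parameter $T$ introduced below. The radius
$R$ is always large in terms of $n$ and $T$. For an operator, $|\cdot|$ is the
Hilbert--Schmidt norm and $\|\cdot\|$ is the operator norm. For a measure,
$|\cdot|$ is the total variation measure and $\|\cdot\|$ is its mass. The
signed Jacobian of a map $P$ is $J_P$.

\section{Proof of the theorems}\label{s:thm}

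In this section we reduce both theorems to Proposition~\ref{p:main}.

Write $M=\HH^n/\Gamma$. A map of degree one is surjective on fundamental
groups, so it defines a connected covering $X\to N$ with deck group $\Gamma$.
Let $V(x,r)$ be the volume of the open ball $B(x,r)\subset X$. These balls are
images of balls of the universal cover. We assume from now on that
\be\label{e:hyp}
 \vol N\le\vol M,\qquad V(x,R)\le V_0(R)\quad\text{for all }x\in X,
\ee
and our goal is to show that $X$ is isometric to $\HH^n$.

The group $\Gamma$ is residually finite, and passing to a subgroup of finite
index affects neither $X$ nor \eqref{e:hyp}. So we may assume that nontrivial
elements of $\Gamma$ move all points of $X$ by more than $10R$. We identify
invariant sets and functions on $X$ and $\HH^n$ with their quotients in $N$ and
$M$. Their volumes and integrals are taken in the quotient.

For a constant $\kappa>0$ let
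$$
 K=\{x\in X: V(x,1)\ge\kappa\},\qquad \delta(x)=\dist(x,K).
$$
Given $T\ge20n$ and $t_0\in[1,T-7n]$, put
$$
 U=\{\delta<t_0\},\qquad Z=\{t_0\le\delta<t_0+7n\}.
$$

\begin{proposition}\label{p:main}
There are $\kappa,c,C>0$ depending only on $n$ with the following property.
If $R$ is large in terms of $n$ and $T$, and \eqref{e:hyp} holds, then for
every such $t_0$ there are a locally Lipschitz map $P\colon U\to M$ with
bounded Jacobian and a number $\D\ge0$ such that:

1. $\int_M|\deg(P,p)-1|\,dp\le C\vol Z$, where $\deg(P,p)$ is the signed
number of preimages of $p$.

2. $\vol N-\int_UJ_P\ge c\D$.

3. $\vol(N\setminus K)\le C\D$.

4. If $\D=0$, then $X$ is isometric to $\HH^n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:degree}]
Suppose that $\vol N\le\vol M$, so that \eqref{e:hyp} holds. By the pigeonhole
principle we can choose $t_0$ with $\vol Z\le CT^{-1}\vol(N\setminus K)$. The
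first three assertions of the proposition give
$$
 c\D\le\vol N-\vol M+C\vol Z\le CT^{-1}\D .
$$
If $T=T(n)$ is large enough, then $\D=0$. Thus $X$ is isometric to $\HH^n$,
and the original manifold $N$ is hyperbolic with the same fundamental group as
$M$. By Mostow rigidity it is isometric to $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem~\ref{t:degree} to the identity map, passing to the orientation
cover if necessary. It shows that $g$ is hyperbolic, and Mostow rigidity
finishes the proof.
\end{proof}

Section~\ref{s:general} collects facts about hyperbolic space. The map $F$ is
built in Section~\ref{s:constr}. In Section~\ref{s:jac} we estimate its
Jacobian and modify it to get $P$. Assertions 2--4 are derived from assertion~1
in Section~\ref{s:corr}. Assertion~1 is proved in Section~\ref{s:cut}, which
does not use Section~\ref{s:corr}.

\section{General computations}\label{s:general}

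\subsection{Barycenters}

Let
$$
 \tau(r)=hV_0(r)/V_0'(r),\qquad b(r)=\int_0^r\tau,\qquad
 b_q=b(\rho(\cdot,q)).
$$
Then $\Delta b_q=h$. The mean of the Busemann functions $\beta$ over the
visual measure of $q$ is also radial about $q$ with Laplacian $h$, so it equals
$b_q$ up to a constant. Since $\Hess\beta=I-d\beta\otimes d\beta$, we have
$$
 \grad b_q=\tau v,\qquad \Hess b_q=I-S_q .
$$
Here $\tau=\tau(\rho(\cdot,q))$, the unit vector $v$ is $\grad\rho(\cdot,q)$
(arbitrary at $q$), and $S_q$ is the visual mean of $d\beta\otimes d\beta$.
The operator $S_q$ is positive definite, has trace $1$, and satisfies
$S_q\ge\tau^2v\otimes v$. Hence $\tau<1$ and
\be\label{e:Sq}
 |S_q-\tau v\otimes v|\lesssim1-\tau .
\ee
The fields $\tau v$ and $S_q$ are $C$-Lipschitz, and $1-\tau(r)\lesssim e^{-r}$.

For a probability measure $\nu$ on $\HH^n$, the function
$\int(b_q-b_q(o))\,d\nu(q)$, where $o$ is any base point, is proper and
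strictly convex. Its minimum point is the \emph{barycenter} $\bary(\nu)$. It is
characterized by $\int\tau v\,d\nu=0$. The Hessian at this point is $I-S$,
where $S=S(\nu)=\int S_q\,d\nu$.

Let $\nu$ depend on a point $x$ of a Riemannian $n$-manifold. Suppose that it
is the normalized image of a measure $\psi(x,y)\,dy$ under a map to $\HH^n$
independent of $x$, and that $\grad_x\psi=-\psi\mathbf w$. Differentiating the
barycenter equation, we get for $z(x)=\bary(\nu)$
\be\label{e:dz}
 (I-S)\,dz=\int\tau v\otimes\mathbf w\,d\nu .
\ee
We call $\int|\mathbf w|^2d\nu$ the \emph{Fisher information} of the family.
The Cauchy--Schwarz inequality for determinants,
$$
 \Bigl(\det\int\xi_1\otimes\xi_2\Bigr)^2\le
 \det\int\xi_1\otimes\xi_1\cdot\det\int\xi_2\otimes\xi_2,
$$
and the inequality of arithmetic and geometric means give
\be\label{e:fisher}
 |J_z|\le\mathcal B(S)\Bigl(h^{-2}\int|\mathbf w|^2d\nu\Bigr)^{n/2},\qquad
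 \mathcal B(S)=\frac{h^n(\det S)^{1/2}}{n^{n/2}\det(I-S)} .
\ee

\begin{lemma}\label{l:BCG}
Let $n\ge3$ and let $S$ be positive definite with trace $1$. Then
$\mathcal B(S)\le1$. If $S$ stays away from $I/n$, then $\mathcal B(S)$ stays
away from $1$.
\end{lemma}

\begin{proof}
The inequality, with equality only at $I/n$, is proved in
\cite[Appendix B]{BCG}. If $S$ tends to a singular operator, then
$\mathcal B(S)\to0$ unless $n=3$ and the limit has rank one. In that case
$\limsup\mathcal B(S)\le4/\sqrt{27}<1$.
\end{proof}

\subsection{Averages of traceless tensors}

Let $SM$ be the unit tangent bundle of $M$. Its fibers carry the probability
measure $dv$, and $SM$ carries the Liouville measure of total mass $\vol M$.
We write $\gamma=\gamma_v$ for the geodesic with initial velocity $v$. In the
next lemma the trivial bound is $r$. The improvement to $\sqrt r$ requires no
spectral gap.

\begin{lemma}\label{l:mixing}
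Let $a$ be a traceless symmetric $2$-tensor on $M$, let $r\ge1$, and put
$\bar u(p)=\int_{S_pM}\int_0^ra(\dot\gamma(t),\dot\gamma(t))\,dt\,dv$. Then
$\|\bar u\|_{L^2}\lesssim\sqrt r\,\|a\|_{L^2}$.
\end{lemma}

\begin{proof}
Define a radial function $H$ on $\HH^n$ by $H(\rho)=0$ for $\rho\ge r$ and
$$
 H'(\rho)=-\sinh\rho\int_\rho^r\frac{dt}{V_0'(t)\sinh t}\qquad(\rho<r).
$$
For $\rho<r$ we have $H''-H'\coth\rho=1/V_0'$. So the traceless parts of
$\Hess H$ and of $d\rho\otimes d\rho/V_0'$ coincide there. No singular terms
arise, since $H'(r)=0$ and $H'=O(\rho^{2-n})$ at the origin. Furthermore,
$$
 V_0'\,\Delta H=1-n\cosh\rho\,\sinh^{n-1}\!\rho\int_\rho^r\sinh^{-n}t\,dt
 =O(e^{-2\rho}+e^{-n(r-\rho)}).
$$
Hence $\|\Delta H\|_{L^1}\lesssim1$. Also $|H|\lesssim e^{-h\rho}$ for
$\rho\ge1$, so $\|H\|_{L^1}\lesssim r$.

For $\phi\in C^\infty(M)$ let $\phi_1$ be the convolution of $\phi$ with $H$.
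Then $\int\bar u\phi=\int\langle a,\Hess\phi_1\rangle$. By Bochner's formula,
with all norms in $L^2$,
$$
 \|\Hess\phi_1\|^2=\|\Delta\phi_1\|^2+h\|d\phi_1\|^2
 \le\|\Delta\phi_1\|^2+h\|\Delta\phi_1\|\,\|\phi_1\|\lesssim r\|\phi\|^2 .
 \qedhere
$$
\end{proof}

\section{The construction}\label{s:constr}

Let $\Omega=\{\delta<T\}\subset X$. Let $d$ be its intrinsic metric, infinite
between different components. In Sections \ref{s:constr}--\ref{s:corr}, balls
are taken in $(\Omega,d)$ and their volumes are denoted by $V_\Omega$.
Integrals in $dy$ are over $\Omega$ itself, not over its quotient. We have
\be\label{e:two}
 V_\Omega(x,T+1)\ge\kappa,\qquad V_\Omega(x,R)\le V_0(R)\qquad(x\in\Omega).
\ee
Put
$$
 A=R^{1/10},\qquad\eta=R^{-1/2},\qquad\lambda=h+\eta,\qquad Q_0=e^{-hR}V_0(R),
$$
and note that $c\le Q_0\le C$. Our basic kernel and its mass are
$$
 k(r)=(e^{-hr}-e^{-hR})_+,\qquad m_0(x)=\int k(d(x,y))\,dy .
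$$
For the hyperbolic metric $m_0$ is of order $R$. In general it may be small,
so we reinforce the kernel.

Since $|\grad m_0|\le h(m_0+Q_0)$, there is $C_1=C_1(n,T)$ such that
$m_0(x)<A$ implies $m_0<C_1A$ on $B(x,T+1)$. Let $\Lambda=\{m_0<C_1A\}$.

\begin{lemma}\label{l:growth}
If $x\in\Lambda$, then $V_\Omega(x,r)\le C_TAe^{(h+\eta/2)r}$ for all $r$, and
$\int e^{-\lambda d(x,y)}dy\le C_TA$.
\end{lemma}

\begin{proof}
For $r\le R$ we have $V_\Omega(x,r)\le C_TAe^{hr}$. This follows from the bound
on $m_0(x)$ if $r\le R-1$, and from \eqref{e:two} otherwise. For $r>R$ take a
maximal $(2T+2)$-separated set in $B(x,r-R+2T+2)$. The $R$-balls around its
points cover $B(x,r)$. So by \eqref{e:two},
$$
 V_\Omega(x,r)\le\kappa^{-1}V_0(R)\,V_\Omega(x,r-R+3T+3).
$$
By induction $V_\Omega(x,r)\le C_T^{1+r/R}Ae^{hr}$, which gives the first
claim. In the integral, the part $d<R$ is at most $m_0(x)+Q_0$. The rest is at
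most $C_TA\eta^{-1}e^{-\eta R/2}\le A$.
\end{proof}

With $C_2=\kappa^{-2}e^{2n(T+1)}$, define
$$
 \psi_1(x,y)=C_2A\int_\Lambda e^{-\lambda d(x,x')-\lambda d(x',y)}\,dx',
 \qquad\psi=k(d)+\psi_1,
$$
where the integral is over $\Lambda\subset X$. Let $m_1(x)=\int\psi_1(x,y)\,dy$
and $m=m_0+m_1$. The kernel $\psi$ is symmetric and $\Gamma$-invariant, and
$|\grad_x\psi_1|\le\lambda\psi_1$. By \eqref{e:two}, the choice of $C_1$ and
$C_2$, and Lemma~\ref{l:growth},
\be\label{e:mass}
 m\ge A\ \text{ on }\Omega,\qquad\int_{\Omega/\Gamma}m_1\le C_TA^3\vol\Lambda .
\ee
The quotient $\Omega/\Gamma$ has finitely many components, each of finite
diameter. So the lemma also shows that $\int\psi(x,y)\,d(x,y)\,dy$ is bounded,
by a constant that may depend on $N$. Let $\nu_x=\psi(x,y)\,dy/m(x)$.

\begin{lemma}\label{l:F}
There is an equivariant Lipschitz map $F\colon(\Omega,d)\to\HH^n$ such that
$F(x)=\bary(F_*\nu_x)$ for all $x\in\Omega$.
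\end{lemma}

\begin{proof}
Constants in this proof may depend on $N$ and $R$. It suffices to treat one
component $\Omega'$ and its stabilizer $\Gamma'$, which is finitely generated.
For equivariant measurable maps $f,f'\colon\Omega'\to\HH^n$ let
$$
 \mathcal E(f,f')=\int_{(\Omega'\times\Omega')/\Gamma'}
 \psi(x,y)\,b\bigl(\rho(f(x),f'(y))\bigr)\,dx\,dy .
$$
This is symmetric, jointly convex, and finite for Lipschitz maps. Hence the
pointwise midpoint $f''$ of $f$ and $f'$ satisfies
$\mathcal E(f'',f'')\le\mathcal E(f,f')$. If $\mathcal E(f,f)<\infty$, the
unique minimizer of $\mathcal E(\cdot,f)$ is $\Pi f(x)=\bary(f_*\nu_x)$.

Let $\mathcal E(f_i,f_i)$ tend to $\inf\mathcal E$. The kernel is bounded below
on $\{d\le R/2\}$. Using chains of balls of radius $T+1$, we find points
$z_i\in\HH^n$ such that $\int_B\rho(f_i,z_i)$ is bounded in $i$ for every ball
$B\subset\Omega'$. In particular, each generator of $\Gamma'$ moves $z_i$ a
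bounded distance. The group $\Gamma'$ is trivial, or infinite cyclic and
loxodromic, or has no fixed point at infinity. In each case we can make $z_i$
bounded by composing $f_i$ with isometries that commute with $\Gamma'$.

The first moments of $(f_i)_*\nu_x$ are now bounded uniformly in $i$ and in $x$
from any ball. Thus the Hessians $I-S$ are bounded below, and by \eqref{e:dz}
the maps $\Pi f_i$ are uniformly Lipschitz and locally uniformly bounded. The
same then holds for $\Pi^2f_i$. Since
$\mathcal E(\Pi^2f_i,\Pi f_i)\le\mathcal E(f_i,f_i)$, a subsequence of these
pairs converges to a minimizing pair. Let $F$ be its midpoint. Then $(F,F)$ is
minimizing, so $F=\Pi F$.
\end{proof}

\section{Estimating the Jacobian}\label{s:jac}

\subsection{The main factor and the correction}

The statements below hold for almost every $x\in\Omega$. We drop $x$ from the
notation and evaluate $\tau$, $v$ and $S_q$ at the point $F(x)$, with $q=F(y)$.
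Let $S=S(F_*\nu)$. Write
$$
 -\grad_x\psi\,dy=hm\,\xi\,\nu',\qquad
 m\nu'=\bigl(e^{-hd}\one_{d<R}+\tfrac\lambda h\psi_1\bigr)dy,
$$
where $\xi=\xi(y)\in T_xX$ and $|\xi|\le1$. Then $\|\nu'-\nu\|\lesssim1/A$, and
\be\label{e:dF}
 (I-S)\,dF=hE,\qquad E=\int\tau v\otimes\xi\,d\nu',\qquad
 \grad m=-hm\int\xi\,d\nu'.
\ee

Introduce three measures on $\HH^n$:
$$
 \alpha=F_*(e^{-hd}\one_{d<R}\,dy),\qquad
 \beta=F_*(e^{-hR}\one_{d<R}\,dy),\qquad\alpha_1=F_*(\psi_1dy).
$$
Thus $mF_*\nu=\alpha-\beta+\alpha_1$ and
$mF_*\nu'=\alpha+\frac\lambda h\alpha_1$. Let
$\alpha_0=e^{-h\rho}\one_{\rho<R}\,dq$ and $\beta_0=e^{-hR}\one_{\rho<R}\,dq$
be the hyperbolic models of $\alpha$ and $\beta$, centered at $F(x)$. The
function
\be\label{e:w}
 w(t)=(1-\tau(t))e^{-ht}V_0'(t)=\bigl(e^{-ht}V_0(t)\bigr)'
\ee
satisfies $w+|w'|\lesssim e^{-t}$. By \eqref{e:w} and \eqref{e:two},
\be\label{e:exact}
 \int(1-\tau)\,d\alpha_0=\|\beta_0\|=Q_0,\qquad\|\beta\|\le Q_0 .
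\ee
This identity is the reason for our choice of $k$. Define
\begin{gather*}
 \sigma=\frac1m\Bigl(\int(1-\tau)\,d(\alpha+\alpha_1)-Q_0\Bigr),\\
 Y_\alpha=\int(1-\tau)\,d(\alpha_0-\alpha)_+,\qquad
 Y_\beta=\|(\beta_0-\beta)_+\|,\qquad Y=Y_\alpha+Y_\beta,\\
 \Phi_1=\min_O\int\tau|\xi-Ov|^2d\nu',
\end{gather*}
where $O$ runs over the orientation-preserving isometries
$T_{F(x)}\HH^n\to T_xX$. Finally, let
$$
 \Phi=|S-I/n|^2+\Phi_1+\sigma^2,\qquad\Psi=\frac{Y^2}{m^2}+\frac{\eta m_1}m .
$$
The function $\Phi$ will be our gain and $\Psi$ an error. Note that
$Y\le2Q_0$, $\sigma\ge-Q_0/A$, $\Phi\lesssim1$ and $\Psi\lesssim A^{-2}$.

\begin{lemma}\label{l:moments}
The operator $S'=\int\tau v\otimes v\,d\nu'$ satisfies
$\tr S'\le1-\sigma+\Psi$, and
$$
 |S'-S|^2+\Bigl|\int v\,d\nu'\Bigr|^2\lesssim\sigma^2+\Psi .
$$
\end{lemma}

\begin{proof}
We have $m\tr S'\le m+\|\beta\|-Q_0-m\sigma+\eta m_1$, which gives the first
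claim. Next, \eqref{e:exact} implies
\be\label{e:TV}
 \int(1-\tau)\,d(|\alpha-\alpha_0|+\alpha_1)+\|\beta-\beta_0\|\le m\sigma+2Y .
\ee
Using $\int\tau v\,d\nu=0$ in the second line, we have
\begin{align*}
 m(S'-S)&=\int(\tau v\otimes v-S_q)\,d(\alpha+\alpha_1)+\int S_q\,d\beta
 +O(\eta m_1),\\
 m\int v\,d\nu'&=\int(1-\tau)v\,d(\alpha+\alpha_1)+\int\tau v\,d\beta
 +O(\eta m_1).
\end{align*}
Replace $(\alpha,\beta,\alpha_1)$ by $(\alpha_0,\beta_0,0)$. Then both sums of
integrals are invariant under rotations, and the first is traceless by
\eqref{e:exact}. So both vanish. Now apply \eqref{e:Sq} and \eqref{e:TV}.
\end{proof}

\begin{proposition}\label{p:jac}
Let $c_0>0$ be sufficiently small in terms of $n$.

1. If $\Phi\le c_0$, then $dF$ is within $C(\Phi+\Psi)^{1/2}$ of an
orientation-preserving isometry, $|\grad m|\lesssim m(\Phi+\Psi)^{1/2}$, and
\be\label{e:logJ}
 -\log J_F\ge c\Phi+n\sigma-C\sigma^2-C\Psi .
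\ee

2. If $\|S\|\le0.8$, then $|dF|\lesssim1$ and $J_F\le1-c\Phi+C/A$.
\end{proposition}

\begin{proof}
1. Let $O$ realize $\Phi_1$. Then
$E=S'O^{-1}+\int\tau v\otimes(\xi-Ov)\,d\nu'$. The claim about $dF$ follows
from \eqref{e:dF} and Lemma~\ref{l:moments}.

For $\grad m$, write $\xi=Ov+\tau(\xi-Ov)+(1-\tau)(\xi-Ov)$. The integrals of
the first two terms are $O((\Phi+\Psi)^{1/2})$. For the third, split $\alpha$
into $\min(\alpha,\alpha_0)$ and $(\alpha-\alpha_0)_+$, and split the measure
on $\Omega$ that it comes from in the same proportion. The second part,
together with $\alpha_1$, is controlled by \eqref{e:TV}. By Cauchy--Schwarz the
first part contributes at most
$$
 \frac1m(m\Phi_1)^{1/2}\Bigl(\int\frac{(1-\tau)^2}\tau\,d\alpha_0\Bigr)^{1/2}
 \lesssim\Phi_1^{1/2}.
$$

We turn to \eqref{e:logJ}. Let $s=\tr S'$, $B=nS-I$ and $B'=nS'/s-I$. These
two operators are small and traceless, $|B-B'|^2\lesssim\sigma^2+\Psi$, and
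$I-S=\frac hn(I-B/h)$. We estimate $\det E$ in two ways. By Cauchy--Schwarz,
$\det E\le(\det S')^{1/2}(s/n)^{n/2}$. Hence
\begin{align*}
 \log J_F&\le n\log s+\tfrac12\log\det(I+B')-\log\det(I-B/h)\\
 &=n\log s-\tfrac14|B'|^2+\tfrac1{2h^2}|B|^2+O(|B|^3+|B'|^3)\\
 &\le n\log s-c|B|^2+C(\sigma^2+\Psi),
\end{align*}
because $2h^2\ge8$. On the other hand, by the polar decomposition and the
inequality of means, there is an orientation-preserving isometry $O'$ with
\be\label{e:AMGM}
 n(\det E)^{1/n}\le\int\tau\langle O'v,\xi\rangle\,d\nu'\le s-\Phi_1/2 .
\ee
Hence $\log J_F\le n\log s-c\Phi_1+C|B|^2$. Take a convex combination of the
two bounds with a small weight on the second, and use $\log s\le-\sigma+\Psi$.
This gives \eqref{e:logJ}.

2. The bound on $dF$ is clear from \eqref{e:dF}. If $\Phi\le c_0$, the bound on
$J_F$ follows from \eqref{e:logJ}, since $\sigma\ge-Q_0/A$. Let $\Phi>c_0$.
Replacing $\nu'$ by $\nu$ in \eqref{e:dF} changes $J_F$ by $O(1/A)$. The
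resulting number $J'$ is at most $\mathcal B(S)$, as in \eqref{e:fisher}.

Suppose that $J'$ is close to $1$. By Lemma~\ref{l:BCG}, $S$ is close to $I/n$.
As in \eqref{e:AMGM}, $\int\tau\langle O'v,\xi\rangle\,d\nu$ is then close to
$1$ for some $O'$. So $\int(1-\tau)\,d\nu$ and $\int\tau|\xi-O'v|^2d\nu$ are
small. Hence $\sigma$ and $\Phi_1$ are small, contrary to $\Phi>c_0$. Thus
$J'\le1-c$.
\end{proof}

\subsection{Degenerate points}

The kernel $k$ vanishes only to first order at $R$, so the Fisher information
of $\nu_x$ may be infinite. This matters where $\|S\|$ is close to $1$, and it
will matter in Section~\ref{s:cut}. At such points we soften the kernel.

Where $\|S\|<0.8$, the function $\|S\|$ is locally $C$-Lipschitz, because so
are $F$, $S_q$ and $x\mapsto\nu_x$ (in total variation). Hence there is an
invariant $C$-Lipschitz function $\chi\colon\Omega\to[0,1]$ that vanishes on
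$U\cap\{\|S\|\le0.6\}$ and equals $1$ where $\|S\|\ge0.7$ or
$\delta\ge t_0+1$. Let
$$
 \hat k(r)=e^{hr}k(r)^2,\qquad
 \hat\psi=\psi-\chi(x)\bigl(k(d)-\hat k(d)\bigr).
$$
Let $\hat\nu_x$ be the normalization of $\hat\psi\,dy$, and define
$P(x)=\bary(F_*\hat\nu_x)$. The map $P$ is equivariant and locally Lipschitz,
and $P=F$ where $\chi=0$. Its restriction to $U$ is the map of
Proposition~\ref{p:main}.

\begin{proposition}\label{p:P}
Almost everywhere in $\Omega$ we have $|J_P|\lesssim1$ and
$J_P\le1-c\Phi+C/A$. Where $\delta>t_0+1$, the Fisher information of
$\hat\nu_x$ is at most $C$.
\end{proposition}

\begin{proof}
For $r<R$ we have
$$
 0\le k-\hat k\le e^{-hR},\qquad|(k-\hat k)'|\le he^{-hR},\qquad
 (\hat k')^2/\hat k=h^2(\hat k+4e^{-hR}).
$$
By \eqref{e:two} and \eqref{e:mass}, the measure $\hat\nu_x-\nu_x$ and its
derivative in $x$ have total variation $O(1/A)$. If $\|S\|\le0.8$, the function
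defining $F(x)$ is uniformly convex on a ball of fixed radius. So $P$,
$S(F_*\hat\nu)$ and $dP$ differ from $F$, $S$ and $dF$ by $O(1/A)$, and
Proposition~\ref{p:jac} applies.

Where $\chi\equiv1$ locally, the Fisher information is at most
$\lambda^2+C/A$, because $|\grad\psi|^2/\psi$ is subadditive in $\psi$. This
covers the points with $\|S\|>0.8$. At these points $\|S(F_*\hat\nu)\|>0.7$,
by the above comparison with the roles of $\nu$ and $\hat\nu$ exchanged. So
$|J_P|\le1-c$ by \eqref{e:fisher} and Lemma~\ref{l:BCG}.
\end{proof}

\section{Estimating the correction term}\label{s:corr}

Define
$$
 \D=\int_U(\Phi+\Psi)+\vol(N\setminus U).
$$
We are going to show that the terms $n\sigma-C\sigma^2$ and $\Psi$ in
\eqref{e:logJ} cost only $o(1)\D$ after integration.

\subsection{Lifting geodesics}

Let $U_0=U\cap\{\Phi\le c_0\}$. Then $\vol(N\setminus U_0)\lesssim\D$. On $U_0$
we have $\|S\|<1/2$ and $P=F$. By the coarea formula there are
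$s_1\in(0.5,0.6)$ and $t_1\in(t_0,t_0+1)$ such that the set
$$
 W=\{\|S\|<s_1,\ \delta<t_1\}\supset U_0
$$
has perimeter at most $C\D$ in $N$. Near the closure of $W$ we have
$|dF|\lesssim1$.

Let $G\subset\HH^n$ be the set of points $p$ that have exactly one
$F$-preimage $x(p)$ in $W$, this preimage lying in $U_0$. Let $G'=x(G)$. We
transfer functions from $G'$ to $G$ without changing the notation. On $G$ put
$$
 a=(dF\,dF^*)^{-1/2}-I,\qquad j=1/J_F=\det(I+a),\qquad\ep=|a|^2,\qquad
 \phi=(\Phi+\Psi)^{1/2}.
$$
Outside $G$ put $a=0$, $j=0$, $\ep=1$ and $\phi=0$. By Proposition~\ref{p:jac},
$|a|\lesssim\phi$, and we take $c_0$ so small that $|a|\le1/(10n)$. Note that
$j\ge1+\tr a-C\ep$ everywhere.

\begin{lemma}\label{l:G}
The numbers $\vol(N\setminus G')$, $\int_M\ep$, $\int_M\phi^2$ and
$\int_M\tr a$ are bounded above by $C\D$.
\end{lemma}

\begin{proof}
Let $n_0(p)$ be the number of preimages of $p$ in $U_0$. Since $\vol Z\le\D$
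and $|J_P|\lesssim1$, the first assertion of Proposition~\ref{p:main} gives
$\int_M|n_0-1|\lesssim\D$. The image of $W\setminus U_0$ has volume at most
$C\D$. So $\vol(M\setminus G)\lesssim\D$ and
$\vol(U_0\setminus G')\le2\int_{M\setminus G}n_0\lesssim\D$. This gives the
first three bounds. The last one follows from
$\int_Mj=\vol G'\le\vol N\le\vol M$.
\end{proof}

For $v\in SM$ and $\gamma=\gamma_v$ put
$$
 a_t=\langle a\dot\gamma(t),\dot\gamma(t)\rangle,\qquad u_t=\int_0^ta_s\,ds .
$$
We shall constantly use the invariance of the Liouville measure. For instance,
it gives $\int_{SM}u_t^2\lesssim t^2\D$.

\begin{lemma}\label{l:lift}
There are functions $e_t\ge\int_0^t\ep(\gamma(s))\,ds$ on $SM$, nondecreasing
in $t$, such that $\int_{SM}e_t\lesssim t\D$ and the following holds. For
almost all $(v,t)$ with $\gamma(0),\gamma(t)\in G$ and $e_t<1$, the points
$x=x(\gamma(0))$ and $y=x(\gamma(t))$ satisfy
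$$
 d(x,y)\le t+u_t+e_t,\qquad
 \Bigl|\frac1{m(x)}-\frac1{m(y)}\Bigr|
 \lesssim\frac1A\Bigl(e_t+\int_0^t\phi(\gamma(s))\,ds\Bigr).
$$
\end{lemma}

\begin{proof}
Regard $W$ as a locally integral current. The geodesics with a common endpoint
at infinity are the fibers of a submersion $\HH^n\to\mathbb R^{n-1}$. Slice $W$
by the composition of $F$ with this submersion, and restrict the slice to the
preimage of $\gamma([0,t])$; see \cite[4.3]{Fed}. For almost all $(v,t)$ we get
an integral $1$-current $\mathcal T$. Its boundary consists of the signed
preimages of the two endpoints and of the corresponding slice of $\pd W$.

Let $e_t$ be the sum of three terms: the mass of $\mathcal T$ outside $G'$, the
mass of the slice of $\pd W$, and $\int_0^t\ep(\gamma(s))\,ds$. Since
$|dF|\lesssim1$ near $\overline W$, the coarea formula bounds $\int_{SM}e_t$ by
$Ct$ times the sum of $\vol(W\setminus G')$, the perimeter of $W$, and
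$\int\ep$. This is at most $Ct\D$.

If $e_t<1$, the slice of $\pd W$ is zero, since its mass is an integer. Then
$\pd\mathcal T=\pm([y]-[x])$. Such a current contains a path from $x$ to $y$ of
length at most its mass \cite[4.2.25]{Fed}. The mass of $\mathcal T$ in $G'$ is
$$
 \int_0^t\one_G\,|(I+a)\dot\gamma|\,ds\le t+u_t+\int_0^t\ep(\gamma(s))\,ds .
$$
This proves the first inequality. For the second, integrate the differential of
$1/m$ over $\mathcal T$. Its norm is at most $C/A$ everywhere, and at most
$C\phi/A$ on $G'$ by Proposition~\ref{p:jac}.
\end{proof}

Since $|a_t|\le1/10$, there is a unique $\zeta=\zeta(v)$ with
$\zeta+u_{R+\zeta}=0$, and $|\zeta|\le\frac{10}9|u_R|\le R/9$. Let $a^*$ be the
supremum of the means of $|a(\gamma(t))|$ over intervals having $R$ as an
endpoint. Let $\bar e=\min(e_{2R},1)$ if $\gamma(0)\in G$, and $\bar e=1$
otherwise. Using the maximal ergodic theorem in $L^2$ for $a^*$, we get
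\be\label{e:zeta}
 |\zeta+u_R|\le|\zeta|a^*,\quad\int_{SM}(a^*)^2\lesssim\D,\quad
 \int_{SM}\zeta^2\lesssim R^2\D,\quad\int_{SM}\bar e\lesssim R\D .
\ee

If $t<R+\zeta-2\bar e$ and $e_t<1$, then $t+u_t+e_t<R$. Use polar coordinates
$(v,t)$ around a point $p\in G$. On the region $t<R+\zeta-2\bar e$,
Lemma~\ref{l:lift} gives
\be\label{e:lower}
 \alpha\ge\theta_te^{-ht}V_0'(t)\,dt\,dv,\qquad
 \beta\ge\one_{e_t<1}\,j(\gamma(t))\,e^{-hR}V_0'(t)\,dt\,dv,
\ee
where $\theta_t=\one_{e_t<1}\,j(\gamma(t))\,e^{-h(u_t+e_t)}$.

\subsection{The first-order term}

Let $w$ be as in \eqref{e:w}, and put
$w_1(t)=w(R)+h\int_t^Rw\lesssim e^{-t}$. Define
$$
 L_1(p)=\int_{S_pM}\int_0^R\bigl(w(t)\tr a(\gamma(t))-w_1(t)a_t\bigr)\,dt\,dv .
$$
Clearly $|L_1|\lesssim1$ and $\int_ML_1^2\lesssim\D$.

\begin{lemma}\label{l:Q}
On $G$ we have $\int(1-\tau)\,d\alpha\ge Q_0+L_1-L_2$, where $L_2\ge0$ and
$\int_GL_2\lesssim\D$. Moreover, $\int_GY_\alpha^2\lesssim\D$.
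\end{lemma}

\begin{proof}
We have
$$
 \theta_t\ge1-hu_t+\tr a(\gamma(t))-Cu_t^2
 -C(1+t)\bigl(e_t+\ep(\gamma(t))\bigr).
$$
Indeed, if $e_t\ge1$ or $\gamma(t)\notin G$, the right-hand side is negative.
Otherwise use $e^{-s}\ge1-s$. The last two terms have integrals
$O((1+t)^2\D)$ over $SM$.

Multiply by $w(t)$ and integrate over $0<t<R+\zeta-2\bar e$. For the first
three terms, this integral differs from the one over $[0,R]$ by
$$
 -w(R)u_R+O\bigl(Re^{-R/2}(\bar e+u_R^2+|\zeta|a^*)\bigr).
$$
By \eqref{e:zeta}, the remainder has integral $O(\D)$ over $SM$. The terms that
are linear in $a$ add up to $L_1$, and $\int_0^Rw=Q_0$. The first claim now
follows from \eqref{e:lower}.

Also by \eqref{e:lower}, $Y_\alpha$ is at most $C$ times the mean over $v$ of
$$
 e^{-R/2}(|\zeta|+\bar e)+\int_0^Re^{-t}
 \bigl(|u_t|+\min(e_t,1)+\ep(\gamma(t))^{1/2}\bigr)\,dt .
$$
This function has norm $O(\D^{1/2})$ in $L^2(SM)$.
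\end{proof}

The next proposition is our counterpart of the vanishing of the first-order
term in \cite{BI}.

\begin{proposition}\label{p:linear}
On $G$ we have $j-1\ge c\Phi+\phi_2-\phi_1$, where $\phi_1\ge0$ and
$$
 \int_G\phi_1\lesssim\frac\D A+\int_U\Psi,\qquad
 \Bigl|\int_G\phi_2\Bigr|\lesssim\frac\D A,\qquad
 \int_G\phi_2^2\lesssim\frac\D{A^2}.
$$
\end{proposition}

\begin{proof}
Let $L=\max(L_1-L_2,-Q_0)$. Then $\sigma\ge L/m$, $|L|\lesssim1$ and
$L^2\lesssim L_1^2+L_2$. For small $c_0$, the function $n\sigma-C\sigma^2$ from
\eqref{e:logJ} increases on $|\sigma|\le c_0^{1/2}$. Therefore
$$
 j-1\ge-\log J_F\ge c\Phi+\frac{nL_1}m-\frac CA(L_1^2+L_2)-C\Psi .
$$
Put $c_1=\int_0^R(w-w_1/n)$, a bounded number, and $L'=L_1-c_1\tr a$.
Substitute $L_1=L'+c_1(j-1)+O(|a|^2)$, move the multiple of $j-1$ to the left,
and divide by $1-nc_1/m$. We obtain the required inequality with
$$
 \phi_2=\omega L',\qquad\omega=\frac n{m-nc_1},\qquad
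 \phi_1=\frac CA(L_1^2+L_2+|a|^2)+C\Psi .
$$

Only the bound on $\int\phi_2$ needs proof. Extend $\omega$ by zero outside
$G$. By invariance of the Liouville measure,
$$
 \int_{SM}\omega(\gamma(t))\,a_t=\frac1n\int_{SM}\omega(\gamma(t))
 \tr a(\gamma(t))=\frac1n\int_M\omega\tr a .
$$
Hence, by the choice of $c_1$,
$$
 \int_G\phi_2=\int_0^R\!\!\int_{SM}
 \bigl(\omega(\gamma(0))-\omega(\gamma(t))\bigr)
 \bigl(w(t)\tr a(\gamma(t))-w_1(t)a_t\bigr)\,dt .
$$
Apply Lemma~\ref{l:lift} where its hypotheses hold, and use
$0\le\omega\lesssim1/A$ elsewhere. This shows that the first factor has norm
$O((1+t)\D^{1/2}/A)$ in $L^2(SM)$. The second factor has norm
$O(e^{-t}\D^{1/2})$.
\end{proof}

\subsection{The second-order terms}

The obvious bound for $\int Y_\beta^2$ is $CR^2\D$, which just fails to be
enough. We improve it by using the upper bound on ball volumes once more.

\begin{lemma}\label{l:ball}
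$\int_GY_\beta^2\lesssim R^{3/2}\D$.
\end{lemma}

\begin{proof}
Define
$$
 I(v)=\frac{\one_{\bar e<1}}{V_0(R)}\int_0^{R+\zeta-2\bar e}
 V_0'(\min(t,R+1))\,j(\gamma(t))\,dt .
$$
By \eqref{e:lower} and \eqref{e:exact}, the mean of $I$ over every fiber is at
most $1$. Let $h_R=V_0'(R)/V_0(R)$, so that $h\le h_R\le C$. Since $V_0'$ grows
exponentially,
$$
 \frac1{V_0(R)}\int_0^{R+\zeta}V_0'(\min(t,R+1))\,dt
 \ge1+h_R\zeta+c\min(\zeta^2,1).
$$
Together with $j\ge1+\tr a-C\ep$ and \eqref{e:zeta}, this gives
\begin{multline*}
 I\ge1-h_Ru_R+\int_0^R\frac{V_0'(t)}{V_0(R)}\tr a(\gamma(t))\,dt\\
 +c\min(\zeta^2,1)-C|\zeta|a^*-C(1+|\zeta|)\bar e .
\end{multline*}
(If $\bar e=1$, the right-hand side is negative.) Integrate over $SM$. The two
linear terms give $(1-h_RR/n)\int_M\tr a\ge-CR\D$, by Lemma~\ref{l:G}. The last
two terms give $O(R^{3/2}\D)$, by \eqref{e:zeta} and Cauchy--Schwarz. Hence
$$
 \int_{SM}\min(\zeta^2,1)\lesssim R^{3/2}\D .
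$$
By \eqref{e:lower}, $Y_\beta$ is at most $C$ times the mean over $v$ of
$\min(|\zeta|,1)+\bar e+a^*$. The lemma follows.
\end{proof}

\begin{lemma}\label{l:small}
For $1\le r\le R^{4/5}$ we have
$\vol(G\cap\{m_0<r\})\lesssim(r^{3/2}+r^2A^{-2})\D$.
\end{lemma}

\begin{proof}
Extend $\phi_1$ and $\phi_2$ by zero outside $G$. By
Proposition~\ref{p:linear}, the function $\phi_3=\tr a-\phi_2+\phi_1+C|a|^2$ is
nonnegative. By the same proposition and Lemma~\ref{l:G},
$\int_M\phi_3\lesssim\D$. Note that $\tr a\le\phi_2+\phi_3$.

Let $1\le t\le R/2$, and let $\iota_t$ be the indicator of the set of $v$ such
that $e_t\ge1$ or $\gamma(t)\notin G$. Then
$$
 \theta_t\ge c\bigl(1-hu_t-(1+h|u_t|)\iota_t\bigr),\qquad
 \int_{SM}(1+h|u_t|)\iota_t\lesssim t^{3/2}\D .
$$
Split $a$ into its traceless part and $(\tr a)I/n$. Apply Lemma~\ref{l:mixing}
to the former, and the bound $\tr a\le\phi_2+\phi_3$ to the latter. We obtain
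$$
 \int_{S_pM}\theta_t\,dv\ge c\bigl(1-f_t(p)-f'_t(p)\bigr),
$$
where $f_t,f'_t\ge0$, $\int_Mf_t^2\lesssim(t+t^2A^{-2})\D$ and
$\int_Mf'_t\lesssim t^{3/2}\D$.

Since $k(d)\ge e^{-hd}/2$ for $d\le R-1$, Lemma~\ref{l:lift} shows that
$m_0\ge c\int_1^{r'}\int\theta_t\,dv\,dt$ on $G$ whenever $r'\le R/2$. Take
$r'=Cr$ with $C$ large. At a point where $m_0<r$, the mean of $f_t+f'_t$ over
$t\in[1,r']$ is then at least $1/2$. The inequalities of Chebyshev and Markov
finish the proof.
\end{proof}

\begin{proposition}\label{p:Psi}
$\int_U\Psi\le C_TR^{-1/20}\D$.
\end{proposition}

\begin{proof}
Consider first the term $Y^2/m^2$. The set $U\setminus G'$ contributes
$O(A^{-2}\D)$. By Lemmas \ref{l:Q} and \ref{l:ball}, the part of $G'$ where
$m\ge R^{4/5}$ contributes $O(R^{-1/10}\D)$. Divide the rest of $G'$ into the
sets $\{r/2\le m<r\}$, where $r=2^{-i}R^{4/5}>A$. By Lemma~\ref{l:small} they
contribute at most
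$$
 C\sum_r(r^{-1/2}+A^{-2})\D\lesssim(A^{-1/2}+A^{-2}\log R)\D
 \lesssim R^{-1/20}\D .
$$
For the other term, Lemmas \ref{l:G} and \ref{l:small} give
$\vol\Lambda\le C_TA^{3/2}\D$. So by \eqref{e:mass},
$$
 \int_U\frac{\eta m_1}m\le C_T\eta A^{7/2}\D=C_TR^{-3/20}\D .\qedhere
$$
\end{proof}

\begin{proof}[Proof of assertions 2--4 of Proposition \ref{p:main}]
2. We have $\int_{G'}(1-J_P)=\int_G(j-1)$. Apply Proposition~\ref{p:linear} on
$G'$ and Proposition~\ref{p:P} on $U\setminus G'$. Since
$\vol(U\setminus G')\lesssim\D$, we get
$$
 \vol N-\int_UJ_P\ge\vol(N\setminus U)+c\int_U\Phi-\frac{C\D}A-C\int_U\Psi
 \ge\bigl(c-C_TR^{-1/20}\bigr)\D .
$$
For large $R$ this is at least $c\D/2$.

3. Let $p\in G$. Suppose that $e_{1/4}<1/8$ for at least half of the directions
at $p$. Each of these geodesics spends at least half of the time interval
$[0,1/4]$ in $G$. By Lemma~\ref{l:lift}, $V(x(p),1)\ge V_0(1/8)/4$. We require
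$\kappa\le V_0(1/8)/4$, so that $x(p)\in K$. The remaining points $p$ form a set
of volume $O(\D)$, and $\vol(N\setminus G')\lesssim\D$.

4. If $\D=0$, the open set $\{\delta>t_0\}$ is empty, so $\Omega=X$. The sets
$G$ and $G'$ have full measure, $a=0$ and $e_t=0$. Thus $F$ is $1$-Lipschitz,
and by Lemma~\ref{l:lift} it does not decrease distances. Its image is closed
and dense, so $F$ is an isometry.
\end{proof}

\section{A cutting trick}\label{s:cut}

It remains to prove the first assertion of Proposition~\ref{p:main}. We replace
the fundamental cycle of $N$ by a homologous cycle that avoids the region far
from $K$ and has a controlled volume over $Z$. In this section distances and
balls are again those of $X$.

We use Whitney's triangulation theorem \cite[Ch.~IV]{Wh} together with Nash's
embedding theorem; see \cite[\S3]{KLM}. For arbitrarily small $\ell$, it gives
a triangulation of $N$ whose simplices have diameter at most $\ell$ and are
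$C$-bi-Lipschitz to regular simplices with edge $\ell$. Here $C$ depends only
on $n$. Fix such a triangulation with $\ell<1/(100n)$, order its vertices, and
lift everything to $X$.

By a \emph{partition} we mean a $\Gamma$-invariant partition of the vertices of
$X$ into cells of diameter at most $R$. It \emph{cuts} an edge if the endpoints
lie in different cells. The $k$-th edge of a simplex $[x_0,\dots,x_n]$ is
$[x_{k-1},x_k]$.

Let $\Sigma_0$ be the set of all $n$-simplices. For $k=1,\dots,n$, choose a
partition $\mathcal P_k$ that minimizes the number, modulo $\Gamma$, of
simplices of $\Sigma_{k-1}$ whose $k$-th edge is cut. Let $\Sigma_k$ be the set
of these simplices. Let $\mu_k$ be the measure that puts a mass $\ell^{n-k}$ at
the first vertex of each simplex of $\Sigma_k$. Put
$Z_0=\{t_0+2n+1<\delta<t_0+4n+2\}$.

\begin{lemma}\label{l:strata}
If $\kappa=\kappa(n)$ is small, then no simplex of $\Sigma_n$ has its first
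vertex outside $K$. Moreover, $\mu_k(Z_0/\Gamma)\lesssim\vol Z$ for all $k$.
\end{lemma}

\begin{proof}
For $r\le1$, modify $\mathcal P_k$ by making the vertices in $B(x,r)$, and in
each of its translates, a new cell. By minimality, the number of simplices of
$\Sigma_k$ whose $k$-th edge lies in the ball is at most the number of
simplices of $\Sigma_{k-1}$ whose $k$-th edge crosses its boundary. A given
edge crosses the boundary only for $r$ in an interval of length at most $\ell$.
Averaging over $r$, we get
$$
 \mu_k(B(x,r))\lesssim\mu_{k-1}\bigl(B(x,r+\tfrac1{2n})\bigr)
 \qquad(r\le\tfrac58).
$$
Hence $\mu_n(B(x,1/8))\lesssim\mu_0(B(x,5/8))\lesssim V(x,1)$. If $x\notin K$
and $\kappa$ is small, the left-hand side is an integer less than $1$. This
proves the first claim.

For the second claim we use the random partition of \cite{CKR}. Take a maximal
invariant $2$-separated subset of $K$. By \eqref{e:hyp}, a ball of radius $R-1$
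contains at most $V_0(R)/\kappa\le e^{CR}$ of its points, and they lie in
distinct orbits. Order the orbits at random, and choose a radius uniformly in
$[R/4,R/2]$. Assign each vertex of $\Omega$ to the first point within this
radius. Such a point exists because $R/4>T+2$.

The $i$-th closest point to a given edge can be the one that cuts it only if
two independent events occur. The radius must fall in an interval of length at
most $\ell$, and the point must precede all closer ones. So the edge is cut
with probability at most $\sum_{i\le e^{CR}}4\ell/(Ri)\lesssim\ell$.

Now replace $\mathcal P_k$ by this random partition inside a layer
$\{r<\delta<r'\}$, and keep it outside. Use minimality and average over the
positions of the two boundary levels, as above. For $r'+2\le T$ we get, in $N$,
$$
 \mu_k\{r<\delta<r'\}\lesssim\mu_{k-1}\{r-2<\delta<r'+2\}.
$$
After $k$ steps starting from $Z_0$, we reach a layer whose $\mu_0$-measure is
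at most $C\vol Z$.
\end{proof}

\begin{proof}[Proof of assertion 1 of Proposition \ref{p:main}]
Extend the family $F_*\hat\nu_x$ from $\{\delta\le T-1\}$ to a weakly
continuous equivariant family $\bar\nu_x$ of probability measures, $x\in X$.
Consider the chain complex spanned by joins $\mathbf y*\mathbf s$. Here
$\mathbf y=(y_1,\dots,y_k)$ is a tuple of points of $\HH^n$ and $\mathbf s$ is
a simplex of $X$; either may be empty. We realize such a join in $\HH^n$ by the
map
$$
 (x,s_0,\dots,s_k)\mapsto
 \bary\Bigl(s_0^2\bar\nu_x+\sum_{i\ge1}s_i^2[y_i]\Bigr),
 \qquad x\in\mathbf s,\quad s_i\ge0,\quad\sum s_i^2=1,
$$
where $[y]$ is the Dirac mass at $y$. This is compatible with boundaries and
with the action of $\Gamma$. An equivariant map $X\to\HH^n$ is unique up to
equivariant homotopy, so the fundamental cycle of $N$ is realized by a cycle
representing $[M]$.

If $\mathbf s\subset Z_0$, the above family of measures has Fisher information
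at most $C$, by Proposition~\ref{p:P}. So if $\dim\mathbf s=n-k$, then by
\eqref{e:fisher} and Lemma~\ref{l:BCG},
\be\label{e:join}
 \text{the realization of }\mathbf y*\mathbf s\text{ has $n$-volume at most }
 C\ell^{n-k}.
\ee

For $k=1,\dots,n$, choose an equivariant map $y_k$ from the vertices of $X$ to
$\HH^n$ that is constant on the cells of $\mathcal P_k$. This is possible
because the cells have trivial stabilizers. Let $\chi_k$ be the function of
$\delta$ that increases linearly from $0$ to $1$ on
$[t_0+2n+2k,\,t_0+2n+2k+1]$ and is constant on both sides. Put $\chi_{n+1}=0$.
If $\chi_{k+1}$ is positive somewhere on a simplex, then $\chi_k=1$ on all of
it.

Define a chain homotopy $H_k$ by
$$
 H_k(\mathbf y*[x_0,\dots,x_i])=(-1)^{|\mathbf y|}\chi_k(x_0)\,
 (\mathbf y,y_k(x_0))*[x_0,\dots,x_i],
$$
where $|\mathbf y|$ is the length of $\mathbf y$, and let $H_k=0$ if
$\mathbf s$ is empty. Put $\Theta_k=\mathrm{id}-\pd H_k-H_k\pd$. For $i\ge1$, a
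direct computation gives
\begin{multline*}
 \Theta_k(\mathbf y*[x_0,\dots,x_i])=(1-\chi_k(x_0))\,\mathbf y*[x_0,\dots,x_i]\\
 +(\mathbf y,D_k(x_0,x_1))*[x_1,\dots,x_i].
\end{multline*}
Here $D_k(x,x')=\chi_k(x)y_k(x)-\chi_k(x')y_k(x')$ is a formal combination of
points, and tuples are expanded multilinearly. Therefore
$\Theta_n\cdots\Theta_1$ sends a simplex $\mathbf s=[x_0,\dots,x_n]$ to
$$
 \sum_{k=0}^n(1-\chi_{k+1}(x_k))\,
 \bigl(D_1(x_0,x_1),\dots,D_k(x_{k-1},x_k)\bigr)*[x_k,\dots,x_n].
$$

Suppose that the term with index $k\ge1$ is nonzero. Then $\chi_k$ is positive
somewhere on $\mathbf s$, so $\chi_1=\dots=\chi_{k-1}=1$ on $\mathbf s$. Thus
the first $k-1$ edges are cut by their partitions, that is,
$\mathbf s\in\Sigma_{k-1}$. The sum of the absolute values of the coefficients
of $D_k$ is at most $2$, and it is at most $\ell$ unless
$\mathbf s\in\Sigma_k$.

Moreover, $\mathbf s\subset Z_0$. For $k<n$ this follows from
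$\chi_{k+1}(x_k)<1$. For $k=n$, the only alternative is that $\chi_n=1$ on
$\mathbf s$. Then $\mathbf s\in\Sigma_n$, which Lemma~\ref{l:strata} excludes.
By \eqref{e:join}, the terms with $k\ge1$ therefore have total volume, modulo
$\Gamma$, at most
$$
 C\sum_{k=1}^n(\mu_{k-1}+\mu_k)(Z_0/\Gamma)\lesssim\vol Z .
$$

The terms with $k=0$ add up to the $P$-image of $U$, plus the $P$-image of a
part of $Z$ with coefficients in $[0,1]$. The latter has volume at most
$C\vol Z$, since $|J_P|\lesssim1$.

Apply $\Theta_n\cdots\Theta_1$ to the fundamental cycle of $N$. The result is
realized by a real Lipschitz cycle representing $[M]$. Such a cycle has
multiplicity $1$ at almost every point of $M$. It differs from the $P$-image of
$U$ by a chain of volume at most $C\vol Z$, which is the first assertion. (If
$K$ were empty, the same computation would give $[M]=0$, so this case does not
occur.) This completes the proof of Proposition~\ref{p:main} and of the
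theorems.
\end{proof}

\end{document}
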